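\documentclass[oneside,12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbf A}
\newcommand{\q}{\mathbf q}
\newcommand{\n}{\mathbf n}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Sharp estimates for a free boundary phase transition]{Sharp estimates and stable rigidity for a free boundary phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free boundary Allen--Cahn equation, in which $u$ is harmonic in $\{|u|<1\}$ and $|\nabla u|=1/\epsilon$ on the boundary of this set. An showed that level surfaces of bounded curvature are uniformly $C^{2,\alpha}$ and have mean curvature $O(\epsilon^{1-\alpha})$. From a first order bound alone, we obtain uniform estimates of every order up to the free boundary, on any Riemannian manifold, together with the sharp expansion
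\[
H=-\epsilon u\,\bigl(|\A|^2+\Ric(\nu,\nu)\bigr)+O(\epsilon^2).
\]
For stable solutions of bounded energy in Euclidean dimension at most seven, we prove these estimates with no assumption on the level surfaces. Consequently, entire stable solutions with the natural energy growth are one-dimensional up to dimension seven, and monotone ones up to dimension eight. The main tool is an explicit function of $\nabla u$ which is a strict subsolution of the linearized problem and is negative near two antipodal directions. It gives a sheeting theorem in every dimension, with no bound on the number of sheets.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the transition layers of the energy
\begin{equation}\label{eq:J}
J_\epsilon(v;D):=\int_D\frac{\epsilon|\nabla v|^2}{2}+\frac{\chi_{(-1,1)}(v)}{2\epsilon},\qquad v:D\to[-1,1],
\end{equation}
which is the Allen--Cahn energy with an indicator function in place of the double well. The factor in the potential is chosen so that critical points solve
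\begin{equation}\label{eq:FB}
\left\{\begin{alignedat}{2}
\Delta u&=0&\quad&\text{in}\quad\Omega:=\{|u|<1\},\\
|\nabla u|&=1/\epsilon&\quad&\text{on}\quad\partial\Omega.
\end{alignedat}\right.
\end{equation}
Throughout, the ambient dimension is $n+1\ge2$ and solutions are \emph{classical}. This means that $u$ is continuous with values in $[-1,1]$, that $\Omega$ lies on one side of its smooth free boundary $\partial\Omega$, and that $u|_\Omega$ is smooth up to $\partial\Omega$.

As $\epsilon\to0$, transition layers concentrate on minimal hypersurfaces; see \cite{Modica} for minimizers with a smooth potential and \cite{AT} for critical points of \eqref{eq:J}. The corresponding rigidity question is De Giorgi's conjecture. It predicts that entire monotone solutions are one-dimensional up to dimension eight, and its stable version predicts the same for stable solutions up to dimension seven. For the quartic potential, Savin \cite{Savin} proved the conjecture under a limit condition. The stable version was recently proved in dimension three \cite{CFFFS,L1}, and under an energy growth condition in dimension four \cite{FSS} and then up to dimension seven \cite{L2}. The manuscript \cite{OAI} removes the growth condition. All these results concern smooth potentials.

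Less is known for \eqref{eq:FB}. Chan, Fern\'andez-Real, Figalli and Serra \cite{CFFS} classified entire stable solutions in $\R^3$, and hence monotone solutions in $\R^4$. Liu, Wang and Wei \cite{LWW} found minimizers in $\R^8$ which are not one-dimensional, and Kamburov \cite{Kam} found monotone examples in $\R^9$. At scales below $\epsilon$, the equation reduces to the one-phase Bernoulli problem. Entire stable solutions of that problem have now been classified up to dimension six \cite{CFFS,FRS,LZ}, and it has a singular minimizing cone in dimension seven \cite{DJ}. We know of no classification for \eqref{eq:FB} itself in dimensions four to seven, even under an energy bound.

Turning to estimates that are uniform in $\epsilon$, Caffarelli and C\'ordoba \cite{CC} showed that Lipschitz level surfaces are $C^{1,\alpha}$. Second order estimates for smooth potentials are due to Wang--Wei \cite{WW} and Chodosh--Mantoulidis \cite{ChM}. The work closest to ours is that of An \cite{An}, who treated \eqref{eq:FB} on a Riemannian manifold. Let $\A$ and $H$ be the second fundamental form and mean curvature of the level surfaces, with respect to $\nu=\nabla u/|\nabla u|$. Assuming that $|\A|$ and $|\Ric|^{1/2}$ are at most $\eta<1/2$, An obtained, for $\alpha\in(0,1)$, the interior bounds
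\begin{equation}\label{eq:An}
\|\A\|_{C^\alpha(\{u=\tau\})}\le C\eta,\qquad
\|H\|_{C^\alpha(\Omega)}\le C\epsilon^{1-\alpha}\max\{\epsilon,\eta\}\eta .
\end{equation}

Our first theorem assumes one derivative less, controls all derivatives, and identifies the exact size of $H$. We work in a coordinate ball $B_1\subset\R^{n+1}$ and put
\[
\q:=|\A|^2+\Ric(\nu,\nu).
\]

\begin{theorem}\label{thm:smooth}
Let $\bar g$ be a smooth metric on $\overline{B_1}$ and let $\lambda\in(0,1)$. There is $\epsilon_0=\epsilon_0(n,\lambda,\bar g)>0$ with the following property. Suppose that $u$ solves \eqref{eq:FB} in $(B_1,\bar g)$, that $\epsilon\le\epsilon_0$, and that
\begin{equation}\label{eq:Lip}
\lambda\le\epsilon|\partial_{n+1}u|\le\epsilon|Du|\le1/\lambda\quad\text{in }\Omega.
\end{equation}
Then, for every $k\ge0$, the following hold in $\overline\Omega\cap B_{1/2}$ with $C=C(n,k,\lambda,\bar g)$:
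\begin{gather}
\epsilon|\nabla^{k+2}u|+|\nabla_\Gamma^k\A|\le C,\label{eq:a}\\
|\nabla_\Gamma^k(H+\epsilon u\q)|+\epsilon|\nabla(H+\epsilon u\q)|\le C\epsilon^2,\label{eq:b}\\
\bigl|\nabla_\Gamma^k\bigl(H-\tfrac{\epsilon^2}{6}\partial_\nu\q\bigr)\bigr|\le C\epsilon^4\quad\text{on }\{u=0\}.\label{eq:c}
\end{gather}
If $\bar g$ is Euclidean and $|\A|\le\eta\le1$ in $\Omega$, then $C$ may be replaced by $C\eta$.
\end{theorem}

\begin{remark}
In the setting of \cite{An}, $\Omega$ is swept out by gradient lines joining the two free boundaries, and $\A$ is bounded. Along these lines $d|\nabla u|/du=-H$, so $\epsilon|\nabla u|=1+O(\epsilon)$. Level surfaces of bounded curvature which meet a small ball cannot cross, so they are nearly parallel there. Hence \eqref{eq:Lip} holds in balls of a fixed small radius, in suitable coordinates. In Euclidean space, \eqref{eq:b} gives \eqref{eq:An} at both endpoints $\alpha=0$ and $\alpha=1$, and it bounds $H$ by $C\epsilon\max\{\epsilon,\eta\}\eta$ in every $C^k$ norm along the level surfaces. On curved manifolds we do not track the dependence on $\eta$.
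\end{remark}

\begin{remark}
The rates $H=O(\epsilon)$, and $H=O(\epsilon^2)$ on $\{u=0\}$, are optimal. Take $\bar g=ds^2+w(s)^2|dy|^2$ with $\log w=s^3-s^2$, and choose small $s_-<0<s_+$ with $w(s_-)=w(s_+)$. The increasing function $u(s)$ with $u(s_\pm)=\pm1$ and $w^nu'$ constant solves \eqref{eq:FB} for some $\epsilon$ comparable to $s_+$. Here $\q=n(2-6s)$ and $\partial_\nu\q=-6n$, so neither leading term vanishes.
\end{remark}

We next remove the hypothesis \eqref{eq:Lip} for stable solutions in Euclidean space. Let $\n$ be the outer normal of $\Omega$ and set $h:=\epsilon\,\partial_\n|\nabla u|=-uH$ on $\partial\Omega$. We call $u$ \emph{stable} if the second variation of $J_\epsilon$ is nonnegative (see \cite{CJK,CFFS}), that is,
\begin{equation}\label{eq:stab}
\int_{\partial\Omega}h\,\xi^2\le\int_\Omega|\nabla\xi|^2
\end{equation}
for all Lipschitz $\xi$ with compact support in the domain of $u$. If $\partial_{n+1}u>0$ in $\Omega$, then $u$ is stable, because $\partial_{n+1}u$ is a positive solution of the linearized problem.

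\begin{theorem}\label{thm:sheet}
For every $n\ge1$ there is $\delta=\delta(n)>0$ such that the following holds. If $u$ is a stable solution in $B_1\subset\R^{n+1}$ with $\epsilon\le\delta$, and
\begin{equation}\label{eq:excess}
\int_{\Omega\cap B_1}\epsilon|\nabla'u|^2+\Bigl|\epsilon|\nabla u|^2-\frac1\epsilon\Bigr|\le\delta,
\end{equation}
then $\frac12\le\epsilon|\partial_{n+1}u|\le\epsilon|\nabla u|\le2$ in $\Omega\cap B_{1/2}$. In particular, \eqref{eq:a}--\eqref{eq:c} hold in $\overline\Omega\cap B_{1/4}$ with $C=C(n,k)$.
\end{theorem}

\begin{theorem}\label{thm:stable}
Let $u$ be a stable solution in $B_1\subset\R^{n+1}$ with $J_\epsilon(u;B_1)\le\Lambda$. Assume either that $n+1\le7$, or that $n+1=8$ and $\partial_{n+1}u\ge0$. If $\epsilon\le\epsilon_0(n,\Lambda)$, then $\nabla u\ne0$ and \eqref{eq:a}--\eqref{eq:c} hold in $\overline\Omega\cap B_{1/2}$, with $C=C(n,k,\Lambda)$.
\end{theorem}

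\begin{corollary}\label{cor:entire}
Let $u$ be a stable solution in $\R^{n+1}$ with $\epsilon=1$. Then $u$ is one-dimensional in each of the following cases:
\begin{enumerate}
\item[(i)] $n+1\le7$ and $\liminf_{R\to\infty}R^{-n}J_1(u;B_R)<\infty$;
\item[(ii)] $n+1=8$, $\partial_{n+1}u\ge0$, and $\liminf_{R\to\infty}R^{-n}J_1(u;B_R)<\infty$;
\item[(iii)] $n$ is arbitrary and, outside a compact set, $\Omega\subset\{|x_{n+1}|\le\delta_n|x|\}$, where $\delta_n>0$ is a dimensional constant.
\end{enumerate}
\end{corollary}

\begin{remark}
In view of \cite{LWW,Kam}, the dimensions in (i) and (ii) are the natural ones. Case (iii) needs no energy bound and parallels a theorem of Colding and Minicozzi \cite{CoM} on minimal hypersurfaces. We have not been able to remove the energy bound in (i) for $4\le n+1\le7$, or in (ii). Thus the unrestricted conjectures for \eqref{eq:FB} are not settled here.
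\end{remark}

\begin{remark}
We do not use any classification for the Bernoulli problem, and Theorem \ref{thm:stable} includes dimension seven, where that classification fails. In this dimension the smallness of $\epsilon$ is necessary. Indeed, let $v$ be a smooth nonflat entire Bernoulli minimizer in $\R^7$ with a free boundary point at the origin \cite{ESV}. Then $u=-1+rv(x/r)$ is a stable solution in $B_1$ with $\epsilon=1$, and as $r\to0$ its energy stays bounded while its Hessian does not.
\end{remark}

Theorem \ref{thm:smooth} is proved with the hodograph transform \cite{KN}. As observed in \cite{An}, the usual argument degenerates when the layer is thin. We avoid this by keeping the equation in variational form. Both free boundary conditions are then conormal, and repeated reflection removes the thinness. The expansions follow from An's equation for $\log|\nabla u|$.

Theorem \ref{thm:sheet} follows the scheme of Bellettini \cite{Bel}, who ran a De Giorgi iteration on the tilt of a stable minimal hypersurface. For \eqref{eq:FB}, the usual Sternberg--Zumbrun test function $|\nabla'u|$ (see \cite{SZ,TW}) gains nothing on two-dimensional configurations. A convex truncation cannot help, since it cannot vanish near both $e_{n+1}$ and $-e_{n+1}$ while detecting every tilt. The new ingredient is a polynomial correction of $|\nabla'u|$ which overcomes both difficulties (Lemma \ref{lem:Phi}). The Sobolev inequality needed for the iteration comes from Serre's compensated integrability \cite{Serre1,Serre2}, which was applied to smooth potentials in \cite{L2}. Theorem \ref{thm:stable} then follows by dimension reduction, as in Schoen--Simon \cite{SS} and Tonegawa--Wickramasekera \cite{TW}.

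\subsection*{Notations}
We write $x=(x',x_{n+1})$ and use the following symbols.
\begin{center}
\begin{tabular}{p{1.8cm}p{11.5cm}}
$U$ & $\epsilon u$, so that $|U|=\epsilon$ and $|\nabla U|=1$ on $\partial\Omega$\\
$D$, $\nabla$ & Coordinate and covariant derivatives\\
$\nabla'$, $\nabla_\Gamma$ & Gradient in $x'$; covariant derivative along level surfaces\\
$H$ & $\dv\nu$, the mean curvature of the level surfaces\\
$\phi$ & $\log(1/|\nabla U|)$\\
$\mu$ & The energy measure $\frac1{2\epsilon}(1+|\nabla U|^2)\chi_\Omega\,dx$\\
$T$ & The stress tensor $\frac12(1+|\nabla U|^2)I-\nabla U\otimes\nabla U$
\end{tabular}
\end{center}

\section{Level Sets as Graphs over a Thin Slab}

In this section and the next, $u$ satisfies \eqref{eq:Lip}.

\begin{lemma}\label{lem:layer}
There is $r=r(\lambda)>0$ such that, if $\epsilon\le r$, every $x_*\in\overline\Omega\cap B_{1/2}$ lies in a \emph{layer}
\[
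\{(y,f(y,t)):(y,t)\in S\}\subset\overline\Omega\cap B_{3/4},\qquad S:=B^n_r(x_*')\times[-\epsilon,\epsilon].
\]
Here $f$ is smooth, $U(y,f(y,t))=t$, $|f_t|\ge\lambda$ and $|Df|\le2\lambda^{-2}$. Layers are relatively open in $\overline\Omega$, and two layers over the same ball are equal or disjoint.
\end{lemma}

\begin{proof}
The map $x\mapsto(x',U(x))$ is a local diffeomorphism of manifolds with boundary, from $\overline\Omega\cap B_1$ to $\R^n\times[-\epsilon,\epsilon]$. By \eqref{eq:Lip}, its local inverses satisfy the stated bounds. For small $r$, every segment in $S$ issuing from the image of $x_*$ therefore lifts to a path that stays in $B_{3/4}$. Since $S$ is convex, these lifts define $f$. The last assertion is the uniqueness of lifts.
\end{proof}

After a reflection we may assume $f_t>0$. For $p=(p',p_t)$ with $p_t>0$, set
\[
L(y,z,p):=\frac{\sqrt{\det\bar g}}2\left(\frac{\bar g^{-1}(\omega,\omega)}{p_t}+p_t\right),\qquad\omega:=(-p',1),
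\]
where $\bar g$ is evaluated at $(y,z)$.

\begin{lemma}\label{lem:EL}
The matrix $a:=L_{pp}(y,f,Df)$ is uniformly elliptic. For all smooth $\varphi$ on $S$ vanishing near the lateral boundary,
\begin{equation}\label{eq:EL}
\int_S L_p(y,f,Df)\cdot D\varphi+L_z(y,f,Df)\,\varphi=0 .
\end{equation}
\end{lemma}

\begin{proof}
The second derivative of $L$ in the direction $\dot p$ is
\[
\frac{\sqrt{\det\bar g}}{p_t}\,\Bigl|(-\dot p',0)-\frac{\dot p_t}{p_t}\omega\Bigr|_{\bar g^{-1}}^2,
\]
which is positive for $\dot p\neq0$. This gives ellipticity. Since $DU=(-D_yf,1)/f_t$, the integral of $L$ over $S$ equals that of $\frac12(|\nabla U|^2+1)$ over the layer. Interior variations of $f$ change neither the layer nor the boundary values of $U$, so harmonicity gives $\dv L_p=L_z$. Finally, $L_{p_t}=\frac12\sqrt{\det\bar g}\,(1-|\nabla U|^2)$ vanishes on $t=\pm\epsilon$.
\end{proof}

We will use the following interior form of a theorem of Dong and Kim \cite{DK}. Let $a$ be uniformly elliptic in a ball $B\subset\R^{n+1}$, measurable in $t$, and H\"older continuous in $y$ uniformly in $t$. If $w$ is a Lipschitz solution of $\dv(aDw+F)=0$, then for $B'\Subset B$ and $1<s<\infty$,
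\begin{equation}\label{eq:DK}
\|Dw\|_{L^s(B')}\le C\bigl(\|w\|_{L^s(B)}+\|F\|_{L^s(B)}\bigr).
\end{equation}

\begin{proposition}\label{prop:f}
For every $m\ge2$ we have $|D^mf|\le C(n,m,\lambda,\bar g)$ on $B_{r/2}^n(x_*')\times[-\epsilon,\epsilon]$. If $\bar g$ is Euclidean, the bound improves to $C\operatorname{osc}_S D_yf$.
\end{proposition}

\begin{proof}
Let $v=\partial_{y_i}f$. Testing \eqref{eq:EL} with $-\partial_{y_i}\varphi$ gives
\begin{equation}\label{eq:lin}
\int_S(aDv+F)\cdot D\varphi=0,\qquad F:=L_{py_i}+L_{pz}v-L_ze_i,
\end{equation}
again with no condition on $\varphi$ at $t=\pm\epsilon$. Extend $v$ to $B_r^n\times\R$ by repeated even reflection. On the reflected copies of $S$, replace $a$ and $F$ by $PaP$ and $PF$, where $P=\operatorname{diag}(1,\dots,1,-1)$. Then $\dv(aDv+F)=0$ in all of $B^n_r\times\R$. All norms below are taken after even reflection, on sets of unit size that shrink slightly at each step.

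Both $v$ and $F$ are bounded. The De Giorgi--Nash theorem \cite[Chapter 8]{GT} and Caccioppoli's inequality give $\alpha>0$ with $[v]_{C^\alpha}\le C$ and $\int_{B_\rho}|Dv|^2\le C\rho^{n-1+2\alpha}$ on all interior balls. Solving $\dv L_p=L_z$ for $f_{tt}$, we find
\begin{equation}\label{eq:ftt}
f_{tt}=b(y,f,Df)\cdot DD_yf+b_0(y,f,Df)
\end{equation}
with smooth $b$ and $b_0$. Hence $D^2f$ satisfies the same integral bound as $Dv$, and Morrey's lemma gives $[Df]_{C^\alpha(S)}\le C$ on a smaller slab. The reflected coefficients may jump in $t$, but they are uniformly H\"older in $y$, so \eqref{eq:DK} applies.

Suppose that the derivatives of $f$ of orders $1,\dots,m$ are bounded in $L^s$ for all $s<\infty$, as they are for $m=1$. Let $w=\partial_y^\beta f$ with $|\beta|=m$. Differentiating \eqref{eq:lin} in $y$ shows that $w$ solves an equation of the same form. The new $F$ is a polynomial, with bounded coefficients, in the derivatives of $f$ of order at most $m$. By reflection and \eqref{eq:DK}, $Dw$ is bounded in every $L^s$. The remaining derivatives of order $m+1$ are bounded by differentiating \eqref{eq:ftt}, using induction on the number of $t$-derivatives. This closes the induction on $m$. Sobolev's embedding, applied to the even extension of each derivative, gives the pointwise bounds.

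In the Euclidean case $L$ depends only on $p$. Then $b_0=0$, $F=0$ in \eqref{eq:lin}, and we may subtract a constant from $v$. At the later steps, every term of $F$ contains a derivative of $f$ of order at least two. So all the bounds carry the factor $\operatorname{osc}D_yf$.
\end{proof}

\section{Proof of Theorem \ref{thm:smooth}}

We use the identities of An \cite[Sections 2 and 3]{An}, which also follow from Bochner's formula:
\begin{equation}\label{eq:phi}
\partial_\nu\phi=H\quad\text{and}\quad\Delta\phi=H^2-\q\quad\text{in }\Omega,\qquad\phi=0\quad\text{on }\partial\Omega.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Inverting $(y,t)\mapsto(y,f)$, Proposition \ref{prop:f} gives \eqref{eq:a}.

For the Euclidean refinement we must show that $\operatorname{osc}D_yf\le C\eta$. The curvature bound gives $|D_y^2f|\le C\eta$. Integrating $\partial_\nu\phi=H$ along gradient lines, which have length at most $C\epsilon$, gives $|\phi|\le C\epsilon\eta$. Since $f_t=e^\phi\sqrt{1+|D_yf|^2}$, the oscillation of $f_t$ in $y$ is at most $C\eta$. So $f(\cdot,t)-f(\cdot,0)$ has oscillation and Hessian bounded by $C\eta$, and hence so does its gradient. The claim follows.

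In the variables $(y,t)$, the function $\phi$ vanishes at $t=\pm\epsilon$, so
\[
\phi=(\epsilon^2-U^2)\psi,
\]
where $-\psi$ is the second divided difference of $\phi(y,\cdot)$ at the nodes $-\epsilon,\epsilon,t$. Thus $-\psi$ is an average of $\frac12\phi_{tt}$ over convex combinations of these nodes. All derivatives of $\psi$ are therefore bounded by $C$, and by $C\eta$ in the Euclidean case. Now \eqref{eq:phi} becomes
\begin{gather}
H=-2U|\nabla U|\psi+(\epsilon^2-U^2)\partial_\nu\psi,\label{eq:H}\\
2|\nabla U|^2\psi+4U\,\nabla U\cdot\nabla\psi-(\epsilon^2-U^2)\Delta\psi=\q-H^2.\label{eq:psi}
\end{gather}
Write $O(\epsilon^m)$ for a function whose derivatives along level surfaces, of each order, are bounded by $C\epsilon^m$ (respectively $C\eta\epsilon^m$). Then $|\nabla U|=e^{-\phi}=1+O(\epsilon^2)$, and $H=O(\epsilon)$ by \eqref{eq:H}. Equation \eqref{eq:psi} gives $\q-2|\nabla U|\psi=O(\epsilon)$. The full gradient of this function is bounded, so \eqref{eq:b} follows from
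\[
H+U\q=U\bigl(\q-2|\nabla U|\psi\bigr)+(\epsilon^2-U^2)\partial_\nu\psi .
\]
On $\{U=0\}$ we have $H=\epsilon^2\partial_\nu\psi=O(\epsilon^2)$. Differentiating \eqref{eq:psi} along $\nu$ there gives
\[
6|\nabla U|^2\partial_\nu\psi-4H|\nabla U|^2\psi-\epsilon^2\partial_\nu\Delta\psi=\partial_\nu\q-2H\partial_\nu H .
\]
Hence $6\partial_\nu\psi=\partial_\nu\q+O(\epsilon^2)$, which is \eqref{eq:c}.
\end{proof}

\section{Key Subsolution for Stable Solutions}

From now on the metric is Euclidean. We begin with a local form of Modica's inequality. The barrier is the one used in \cite[Section 4]{An}.

\begin{lemma}\label{lem:grad}
If $u$ is a solution in $B_R(x)$, with $x\in\overline\Omega$ and $R\ge8\epsilon$, then $|\nabla U(x)|^2\le1+C(n)\epsilon^2/R^2$.
\end{lemma}

\begin{proof}
We first show that $|\nabla U|\le C$ at every $y\in\Omega\cap B_{R/2}(x)$. Let $d$ be the distance from $y$ to $\partial\Omega$. If $d\ge\epsilon$, this is the interior gradient estimate. Otherwise, one of the positive harmonic functions $v=\epsilon\pm U$ vanishes at a point of $\partial B_d(y)$, where $|\nabla v|=1$. Harnack's inequality in $B_d(y)$ gives $v(y)\le Cd$, and then $|\nabla v(y)|\le Cv(y)/d\le C$.

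On $\{|\nabla U|>1\}\cap\Omega\cap B_{R/2}(x)$, the function
\[
y\mapsto|\nabla U|^2-1-MR^{-2}\bigl(|y-x|^2+(n+1)(\epsilon^2-U^2)\bigr)
\]
is subharmonic, because $\Delta U^2=2|\nabla U|^2>2$. For $M=M(n)$ large, it is nonpositive on the boundary of this set. The maximum principle concludes the proof.
\end{proof}

The stress tensor satisfies $\dv T=0$ in $\Omega$ and $T\n=0$ on $\partial\Omega$. Hence
\begin{equation}\label{eq:T}
\int_\Omega T:DX=0
\end{equation}
for every compactly supported Lipschitz vector field $X$. The eigenvalues of $T$ are $\frac12(1+|\nabla U|^2)$, with multiplicity $n$, and $\frac12(1-|\nabla U|^2)$.

\begin{lemma}\label{lem:Sob}
Let $u$ be a solution in $B_1$ with $\epsilon\le\epsilon_0(n)$. For Lipschitz $\xi$ supported in $B_{3/4}$,
\[
\Bigl(\int|\xi|^{\frac{2(n+1)}n}d\mu\Bigr)^{\frac n{n+1}}\le C(n)\int\bigl(|\nabla\xi|^2+\xi^2\bigr)d\mu .
\]
\end{lemma}

\begin{proof}
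Serre's inequality \cite{Serre1,Serre2} states the following. If $G$ is a bounded, compactly supported field of positive semidefinite matrices on $\R^{n+1}$ whose divergence is a finite measure, then
\[
\int(\det G)^{1/n}\le C(n)\,\|\dv G\|^{(n+1)/n},
\]
where $\|\cdot\|$ is the total variation. Take $G=\xi^2(T+\epsilon I)\chi_\Omega$. By Lemma \ref{lem:grad}, $G\ge0$ and $\det G\ge c\,\epsilon\,\xi^{2(n+1)}\chi_\Omega$. Moreover,
\[
\|\dv G\|\le C\int_\Omega|\nabla\xi^2|+\epsilon\int_{\partial\Omega}\xi^2,\qquad
\epsilon\int_{\partial\Omega}\xi^2=\int_\Omega\dv(\xi^2U\nabla U)\le C\int_\Omega\xi^2+|\nabla\xi^2| .
\]
Since $\mu$ is comparable to $\epsilon^{-1}\chi_\Omega\,dx$ on $B_{3/4}$, the powers of $\epsilon$ cancel and the lemma follows.
\end{proof}

We now define the test function. For $p=(p',s)\in\R^n\times\R$, put $z=s+i|p'|$ and
\[
\Psi(p):=51+|p|^2+32s^6-\operatorname{Re}\bigl(75z^2+10z^4+z^6\bigr).
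\]
This is a polynomial in $|p'|^2$ and $s^2$. For $\kappa\in[0,\frac12]$, $\gamma\in[0,1]$ and a large constant $K=K(n)$, let
\[
\Phi_\kappa^\gamma(p):=K\sqrt{|p'|^2+\gamma^2}+\Psi(p)-\frac\kappa2(1+|p|^2),\qquad\Phi_\kappa:=\Phi_\kappa^0 .
\]

\begin{lemma}\label{lem:Phi}
If $K$ is large enough, then the following hold.
\begin{enumerate}
\item[(a)] $\Phi_0(\pm e_{n+1})=-2$, and $\Phi_{1/2}>0$ on $\{|p|\le2,\ |s|\le\frac12\}$.
\item[(b)] If $\gamma>0$ and $|p|=1$, then $|p\cdot D\Phi_\kappa^\gamma-\Phi_\kappa^\gamma|\le K\gamma$.
\item[(c)] If $\gamma>0$ and $|p|\le2$, then $\tr\bigl(D^2\Phi_\kappa^\gamma(p)M^2\bigr)\ge\frac12|M|^2$ for every symmetric trace-free matrix $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\Psi(0,s)=51-74s^2-10s^4+31s^6$. This equals $-2$ at $s=\pm1$ and exceeds $31$ for $|s|\le\frac12$. Also $\Psi(p)\ge\Psi(0,s)-C|p'|$ for $|p|\le2$, so it suffices to take $K\ge C$.

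(b) On the unit sphere write $z=e^{i\vartheta}$. Then
\[
p\cdot D\Psi-\Psi=160\cos^6\vartheta-50-75\cos2\vartheta-30\cos4\vartheta-5\cos6\vartheta=0,
\]
because $32\cos^6\vartheta=10+15\cos2\vartheta+6\cos4\vartheta+\cos6\vartheta$. The term $1+|p|^2$ also contributes zero, and the square root contributes $-K\gamma^2/\sqrt{|p'|^2+\gamma^2}$.

(c) Choose an orthonormal basis $e_1,\dots,e_n$ of $\R^n$ with $p'$ a multiple of $e_1$. The Hessian of the square root is at least $\frac13\sum_{j=2}^ne_j\otimes e_j$. The Hessian of $\Psi$ is bounded. Its trace on the plane $E=\operatorname{span}(e_1,e_{n+1})$ is the Laplacian of $\Psi$ in the two variables $(|p'|,s)$, which is $4+960s^4\ge4$.

Let $m^2=\sum_{j=2}^n|Me_j|^2$. Let $M_0$ be the trace-free part of the $E\times E$ block of $M$, extended by zero. Since $M$ is symmetric and trace-free, $|M-M_0|\le Cm$. The square of a symmetric trace-free $2\times2$ matrix is a multiple of the identity, so $M_0^2=\frac12|M_0|^2I_E$. Therefore
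\[
\tr\bigl(D^2\Phi_0^\gamma M^2\bigr)\ge2|M_0|^2-C|M_0|m-Cm^2+\tfrac K3m^2\ge|M|^2
\]
for large $K$. The term containing $\kappa$ subtracts $\kappa|M|^2\le\frac12|M|^2$.
\end{proof}

\begin{lemma}\label{lem:Cacc}
Let $u$ be stable, and let $\zeta$ be a Lipschitz cutoff such that $|\nabla U|\le2$ on $\Omega\cap\spt\zeta$. Put $w_\kappa:=\Phi_\kappa(\nabla U)_+$ for $\kappa\in[0,\frac12]$. Then, with $C=C(n)$,
\begin{equation}\label{eq:Cacc}
\int_\Omega|D^2U|^2\zeta^2\le C\int_\Omega|\nabla\zeta|^2,\qquad
\int_\Omega|\nabla(w_\kappa\zeta)|^2\le C\int_\Omega w_\kappa^2|\nabla\zeta|^2 .
\end{equation}
\end{lemma}

\begin{proof}
On $\partial\Omega$, the vector $\nabla U$ is normal and has length one, so $\partial_\n\nabla U=h\nabla U$. Hence, for smooth $\Phi$, the function $v=\Phi(\nabla U)$ satisfies
\[
\Delta v=\tr\bigl(D^2\Phi\,(D^2U)^2\bigr)\quad\text{in }\Omega,\qquad
\partial_\n v=h\,\nabla U\cdot D\Phi(\nabla U)\quad\text{on }\partial\Omega.
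\]
Integration by parts gives
\begin{equation}\label{eq:parts}
\int_\Omega|\nabla(v_+\zeta)|^2+\int_\Omega v_+\zeta^2\Delta v=\int_\Omega v_+^2|\nabla\zeta|^2+\int_{\partial\Omega}v_+\zeta^2\partial_\n v .
\end{equation}
For $\Phi=\frac12(1+|p|^2)$ we have $\Delta v=|D^2U|^2$ and $\partial_\n v=hv$. The first inequality in \eqref{eq:Cacc} then follows from \eqref{eq:stab}.

Next take $\Phi=\Phi_\kappa^\gamma$, use Lemma \ref{lem:Phi}(b) and (c), and let $\gamma\to0$. With $w=w_\kappa$ and $\xi=w\zeta$, lower semicontinuity gives
\begin{equation}\label{eq:key}
\int_\Omega|\nabla\xi|^2+\frac12\int_\Omega w\zeta^2|D^2U|^2\le\int_\Omega w^2|\nabla\zeta|^2+\int_{\partial\Omega}h\xi^2 .
\end{equation}
By stability, $\int_\Omega w\zeta^2|D^2U|^2\le2\int_\Omega w^2|\nabla\zeta|^2$. Since $w\le C$, we deduce
\begin{align*}
\int_{\partial\Omega}h\xi^2=\int_\Omega\dv\bigl(\xi^2D^2U\,\nabla U\bigr)
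&\le\frac12\int_\Omega|\nabla\xi|^2+C\int_\Omega\xi^2|D^2U|^2\\
&\le\frac12\int_\Omega|\nabla\xi|^2+C\int_\Omega w^2|\nabla\zeta|^2 .
\end{align*}
Inserting this in \eqref{eq:key} proves the second inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:sheet}}

\begin{proof}[Proof of Theorem \ref{thm:sheet}]
By Lemma \ref{lem:grad}, $|\nabla U|\le2$ in $\Omega\cap B_{3/4}$. Set
\[
\kappa_j=\tfrac12(1-2^{-j}),\qquad r_j=\tfrac12+2^{-j-2},\qquad Y_j=\int_{B_{r_j}}w_{\kappa_j}^2\,d\mu .
\]
Since $\Phi_0$ is negative near $\pm e_{n+1}$, we have $(\Phi_0)_+^2\le C\bigl(|p'|^2+\bigl|1-|p|^2\bigr|\bigr)$ for $|p|\le2$. Thus \eqref{eq:excess} gives $Y_0\le C\delta$.

Where $w_{\kappa_{j+1}}>0$ we have $w_{\kappa_j}\ge2^{-j-3}$. Hence
\[
\mu\bigl(\{w_{\kappa_{j+1}}>0\}\cap B_{r_j}\bigr)\le C4^jY_j .
\]
Let $\zeta$ be supported in $B_{r_j}$ and equal to $1$ on $B_{r_{j+1}}$, with $|\nabla\zeta|\le C2^j$. H\"older's inequality and Lemmas \ref{lem:Sob} and \ref{lem:Cacc}, applied to $w_{\kappa_{j+1}}\zeta$, give
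\[
Y_{j+1}\le C\,(4^jY_j)^{1+\frac1{n+1}} .
\]
For small $\delta$ this forces $Y_j\to0$. So $\Phi_{1/2}(\nabla U)\le0$ in $\Omega\cap B_{1/2}$, and Lemma \ref{lem:Phi}(a) gives $|\partial_{n+1}U|\ge\frac12$ there. The last assertion is Theorem \ref{thm:smooth}, rescaled to $B_{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:stable} and Corollary \ref{cor:entire}}

A Radon measure $\mu$ on an open set $\mathcal O$ is a \emph{limit measure} if it is the weak limit of the energy measures $\mu_j$ of stable solutions $u_j$ with $\epsilon_j\to0$. We require each compact subset of $\mathcal O$ to lie in the domain of $u_j$ for large $j$. When $n+1=8$, we also require $\partial_{n+1}u_j\ge0$.

The function $u(x+r\,\cdot)$ is a stable solution with parameter $\epsilon/r$, and its energy measure is $\mu_{x,r}:=r^{-n}\mu(x+r\,\cdot)$. A \emph{tangent measure} at $x$ is a limit of $\mu_{x,r}$ along a sequence $r\to0$. By a diagonal argument, tangent measures of limit measures are limit measures on $\R^{n+1}$. We call $\mu$ a \emph{cone} if $\mu_{0,r}=\mu$ for all $r>0$. The zero measure is allowed throughout.

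\begin{lemma}\label{lem:cone}
A limit measure has tangent measures at every point, and they are cones. If $\mu$ is a cone, every tangent measure at $x$ is invariant under translations along $x$, and under every linear space of translations that preserves $\mu$.
\end{lemma}

\begin{proof}
Along a subsequence, $\epsilon_j^{-1}\nabla U_j\otimes\nabla U_j\,\chi_{\Omega_j}dx$ converges to a positive semidefinite matrix measure $N$. Lemma \ref{lem:grad} gives $\tr N\le\mu$, and \eqref{eq:T} gives $\dv(\mu I-N)=0$. Take $x=0$, and test with $\varphi(|y|/r)y$, where $\varphi$ is a smooth nonincreasing cutoff, constant near $0$. With $\hat y=y/|y|$, we obtain
\[
\frac d{dr}\Bigl(r^{-n}\!\int\varphi\,d\mu\Bigr)=r^{-n-1}\!\int\varphi\,d(\mu-\tr N)+r^{-n-2}\!\int|\varphi'|\,|y|\,dN(\hat y,\hat y)\ge0 .
\]
So tangent measures exist, and for them the left side vanishes identically. For a tangent measure this means that $\tr N=\mu$ and $Ny=0$. Testing with $\varphi(y)y$, for an arbitrary test function $\varphi$, then gives
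\[
\int(n\varphi+y\cdot\nabla\varphi)\,d\mu=0,
\]
which says that $\mu$ is a cone. For a cone, this identity rescales to
\[
\int\bigl(x\cdot\nabla\varphi+r(n\varphi+y\cdot\nabla\varphi)\bigr)\,d\mu_{x,r}=0 .
\]
Letting $r\to0$ gives the invariance along $x$. The remaining invariances pass directly to the limit.
\end{proof}

We call $x$ a \emph{flat point} of $\mu$ if some tangent measure at $x$ is supported in a hyperplane.

\begin{lemma}\label{lem:flat}
Let $x$ be a flat point of $\mu=\lim\mu_j$. There is a unit vector $e$ such that $\frac12\le|\partial_eU_j|\le|\nabla U_j|\le2$ in $\Omega_j$, in a fixed neighborhood of $x$, for all large $j$. Along a subsequence, in a smaller neighborhood, $\Omega_j$ consists of $\theta\ge0$ layers. Their level surfaces converge smoothly to a single minimal graph $\Sigma\ni x$, and $\mu=2\theta\,\mathcal H^n|_\Sigma$ there.
\end{lemma}

\begin{proof}
Choose coordinates in which $x=0$ and the hyperplane is $\{x_{n+1}=0\}$. After a dilation, $\mu(\overline{B_2})$ is bounded and $\int_{\overline{B_2}}|x_{n+1}|\,d\mu$ is as small as we wish. The same then holds for $\mu_j$ when $j$ is large. We have
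\[
T_{n+1,n+1}=|\nabla'U|^2+\tfrac12(1-|\nabla U|^2).
\]
Use \eqref{eq:T} with $X=\zeta x_{n+1}e_{n+1}$, where $\zeta\ge0$ is supported in $B_{3/2}$ and equals $1$ on $B_1$. Together with Lemma \ref{lem:grad}, this bounds the left side of \eqref{eq:excess} by
\[
C\int_{B_2}|x_{n+1}|\,d\mu_j+C\epsilon_j^2\mu_j(B_2).
\]
Theorem \ref{thm:sheet} now gives the first assertion.

By Lemma \ref{lem:layer}, the part of $\Omega_j$ near $0$ is covered by disjoint, hence ordered, layers over a fixed ball. Each layer carries a definite amount of energy, so their number is bounded. By Proposition \ref{prop:f} and \eqref{eq:b}, along a subsequence each layer converges smoothly to a minimal graph, and its energy converges to twice the area. These graphs are ordered. Those through $0$ coincide by the strong maximum principle, and the others miss a neighborhood of $0$.
\end{proof}

\begin{proposition}\label{prop:cones}
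If $n+1\le8$, every limit measure which is a cone is supported in a hyperplane. Consequently, every point of a limit measure is flat.
\end{proposition}

\begin{proof}
We show, by induction on $m=0,\dots,n$, that the claim holds for cones $\mu\ne0$ that are invariant under a subspace $V$ of dimension $n-m$. Such a cone is the product of Lebesgue measure on $V$ with a measure on $V^\perp=\R^{m+1}$ that is homogeneous of degree $m$. For $m=0$, the latter is a multiple of $\delta_0$, and the claim holds.

Let $m\ge1$. Then $\mu(V)=0$. By Lemma \ref{lem:cone} and the induction hypothesis, all points outside $V$ are flat. Lemma \ref{lem:flat} gives $\spt\mu=\mathcal C\times V$, where $\mathcal C\subset\R^{m+1}$ is a minimal cone that is smooth and embedded away from $0$.

\smallskip
\emph{The case $m=1$.} Here $\mathcal C$ is a finite union of rays with unit directions $\omega_i$. Suppose that it is not a line. Write points as $(y,z)\in\R^2\times V$. Let $D_\rho\subset\R^2$ be the closed disk of radius $\rho<1$, and let $Z$ be the closed unit ball of $V$. Apply Lemma \ref{lem:flat} on the compact set $\partial D_\rho\times Z$, and take $j$ large along the resulting subsequence.

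Fix $z\in Z$ and a regular value $t\in(-\epsilon_j,\epsilon_j)$ of $U_j(\cdot,z)$. The set $\{U_j(\cdot,z)=t\}\cap D_\rho$ consists of disjoint arcs and closed curves. Each endpoint of an arc is close to some $\rho\omega_i$, and the arc is nearly radial there. Each $\rho\omega_i$ is close to at least one endpoint. Some arc must join directions $\omega_i,\omega_k$ with $\omega_k\ne-\omega_i$, where $k=i$ is allowed. Otherwise $\mathcal C$ would contain two distinct lines, and the corresponding arcs would cross.

Along this arc $\nabla_yU_j$ does not vanish, so it always points to the same side. The values of $\nabla U_j$ at the two ends are therefore close to the images of $-\omega_i$ and $\omega_k$ under one and the same rotation by a right angle. Hence the integral of $|D^2U_j|$ along the arc is at least a constant $c>0$ that depends only on $\mathcal C$. We integrate in $t$ and $z$, using Sard's theorem and the coarea formula, and then apply \eqref{eq:Cacc}:
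\[
c\le C\int_{D_\rho\times Z}|D^2U_j|\,d\mu_j\le C\mu_j(D_\rho\times Z)^{1/2}.
\]
Here $C$ does not depend on $j$ or $\rho$. Letting $j\to\infty$ gives $c\le C\rho^{1/2}$, which is false for small $\rho$.

\smallskip
\emph{The case $2\le m\le6$.} Let $\mathcal C_1$ be a component of $\mathcal C\setminus\{0\}$ and let $\Sigma=\mathcal C_1\times V$. The link of $\mathcal C_1$ is closed and embedded, so $\Sigma$ is two-sided. The multiplicity $\theta\ge1$ is constant on $\Sigma$. Extend $\xi\in C_c^\infty(\Sigma)$ to be constant along normal lines near $\Sigma$, and cut it off away from the rest of $\spt\mu$. By \eqref{eq:b}, $h=\epsilon_j|\A|^2+O(\epsilon_j^2)$ on $\partial\Omega_j\cap\spt\xi$. Dividing \eqref{eq:stab} by $2\theta\epsilon_j$ and passing to the limit, we get
\[
\int_\Sigma|\A|^2\xi^2\le\int_\Sigma|\nabla_\Sigma\xi|^2 .
\]
Using wide cutoffs in $V$, we see that $\mathcal C_1$ is stable. By Simons' theorem \cite{Simons}, a stable minimal hypercone of dimension $2\le m\le6$ with smooth link is a hyperplane. Two hyperplanes in $\R^{m+1}$ meet away from $0$, so $\mathcal C$ has only one component.

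\smallskip
\emph{The case $m=n=7$.} Now $\partial_{n+1}u_j\ge0$. Let $\nu$ be a unit normal of a component $\mathcal C_1$. On each layer $\nabla U_j\to\pm\nu$, so the Jacobi field $\nu_{n+1}$ does not change sign locally. By the strong maximum principle and connectedness, it vanishes either nowhere or everywhere. In the first case, integrating $\Delta\nu_{n+1}+|\A|^2\nu_{n+1}=0$ over the link gives $\A=0$. In the second case, $\overline{\mathcal C_1}$ is invariant under vertical translations. It is then smooth at its vertex, and so it is a hyperplane. As before, there is only one component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
We claim that there is $\rho=\rho(n,\Lambda)>0$ with the following property. If $\epsilon\le\rho$, then for each $x\in B_{1/2}$ some unit vector $e$ satisfies
\[
\tfrac12\le|\partial_eU|\le|\nabla U|\le2\quad\text{in }\Omega\cap B_\rho(x).
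\]
Otherwise there are solutions $u_j$ and points $x_j$ for which this fails with $\rho=1/j$. Along a subsequence, $x_j\to x$ and $\mu_j$ converges to a limit measure on $B_1$. The point $x$ is flat by Proposition \ref{prop:cones}, and Lemma \ref{lem:flat} gives a contradiction. The theorem follows by applying Theorem \ref{thm:smooth} in the balls $B_\rho(x)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entire}]
It suffices to show that $D^2u=0$ in $\Omega$. Then either $u$ is constant, or the components of $\Omega$ are slabs of width two, which are parallel because they are disjoint.

In cases (i) and (ii), apply Theorem \ref{thm:stable} to $u(R\,\cdot)$, with $\epsilon=1/R$, along a sequence $R\to\infty$ on which $R^{-n}J_1(u;B_R)$ is bounded. Then \eqref{eq:a} gives $|D^2u|\le C/R$ in $\Omega\cap B_{R/2}$, so $D^2u=0$.

In case (iii), Lemma \ref{lem:grad} gives $|\nabla u|\le1$, so $0\le T\le I$. Use \eqref{eq:T} with $X=\xi^2x_{n+1}e_{n+1}$. The Cauchy--Schwarz inequality for $T$ yields
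\[
\int_\Omega T_{n+1,n+1}\,\xi^2\le4\int_\Omega x_{n+1}^2|\nabla\xi|^2 .
\]
The entry $T_{n+1,n+1}$ vanishes only when $\nabla u=\pm e_{n+1}$, so it is at least $c(n)>0$ where $w_0>0$. Take $\xi=w_0\zeta$, with $\zeta$ a standard cutoff between $B_R$ and $B_{2R}$. For large $R$, \eqref{eq:Cacc} gives
\[
\int_{\Omega\cap B_R}w_0^2\le C(n)\,\delta_n^2\int_{\Omega\cap B_{2R}}w_0^2 .
\]
Choose $\delta_n$ so that $C(n)\delta_n^2\le2^{-n-2}$. Since $w_0$ is bounded, these integrals grow at most like $R^{n+1}$, and iteration gives $w_0\equiv0$. By Lemma \ref{lem:Phi}(a), $|\partial_{n+1}u|\ge\frac12$ throughout $\Omega$. Theorem \ref{thm:smooth}, applied to $u(R\,\cdot)$ with $R\to\infty$, now gives $D^2u=0$.
\end{proof}

\end{document}
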